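# Universality and chiral symmetry breaking in the quenched instanton liquid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a chiral random matrix whose rows and columns sit at independent uniform points of a $d$-dimensional torus. Its entries are independent complex Gaussians with a variance $f(x-y)$ that decays like $|x-y|^{-\alpha}$. This is the quenched instanton liquid with independent orientation factors, and the physical exponent is $\alpha=2d-2$. The density and the profile are fixed, and only the volume tends to infinity.

We show that the law of a zero mode is given exactly by a Schrödinger (matrix scaling) system with exponential weights. A massive version of this formula shows that the chiral condensate $\Sigma$ is finite if and only if $(1-\hat f)^{-2}$ is integrable near the origin. This covers the physical exponent for every $d\ge3$, with $d=4$ as a borderline case.

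Whenever $\Sigma$ is finite, we prove that the lowest modes are delocalized and that the smallest singular values, scaled by $\Sigma$ times the volume, have Bessel statistics. This proves the Shuryak–Verbaarschot conjecture for the model, at every density.

## 1 Introduction

Shuryak and Verbaarschot [22] conjectured that the smallest eigenvalues of the Euclidean Dirac operator are universal when chiral symmetry is broken. After multiplication by the volume and by the chiral condensate, they should be distributed like the smallest singular values of a large Gaussian matrix, that is, according to the Bessel kernel [10, 25]. This conjecture underlies the use of chiral matrix models in quantum chromodynamics, including the two-matrix model of Akemann, Damgaard, Osborn and Splittorff [3].

The Bessel kernel is known to be stable under changes of the matrix model. See [2, 13] for one-matrix models, Delvaux, Geudens and Zhang [6] for the chiral two-matrix model with one quadratic potential, and Tao and Vu [23] for i.i.d. entries. These are all mean-field models. The conjecture, however, concerns an operator in Euclidean space with a fixed number of degrees of freedom per unit volume. For such an operator one must also exclude Anderson localization.

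For non-chiral models with spatial structure, bulk universality is known for band matrices whose band width is a power of the system size [8, 27]. It is also known for the Anderson model when the disorder is a negative power of the size [26]. The authors of [26] announce a sequel on small fixed disorder. Their work builds on the preprints [17], which treat absolutely continuous spectrum on $\mathbb Z^d$ and bulk statistics on random regular graphs. We know of no earlier proof of hard edge universality for a Euclidean model in which only the volume grows.

In this paper we give such a proof for a version of the instanton liquid [20], the model on which the conjecture was first tested [22, 24]. Each instanton and each anti-instanton carries one zero mode. On the span of these modes the Dirac operator is
$$\begin{pmatrix}0&\Phi\\ \Phi^*&0\end{pmatrix}.$$
The overlap $\Phi_{ij}$ is an orientation factor times a function of the distance that decays like the free propagator, $|x|^{1-d}$. We take the positions independent and uniform, and the function of the distance strictly positive. We take the orientation factors to be independent complex Gaussians, as they are in the limit of many colours. A related power-law model was studied numerically in [11].

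Simulations of quenched instanton ensembles show a peak in the spectral density at the origin and suggest a divergent condensate [18, 21]. We determine exactly when the condensate of our model diverges. In four dimensions it is finite for overlaps of order $|x|^{-3}$, and infinite for every faster power.

Our starting point is an exact formula for the zero modes. It combines a Kac–Rice computation with the moment map, as in the theory of random polynomial systems [9, 15]. Its massive version uses the Poisson determinant identity of [7], and resembles the random potential of [19]. The main new step is to show that the resulting nonlinear system is elliptic at every density, so that no small parameter is needed. To pass from zero modes to singular values we sample small corners of an inverse matrix, an idea of Tao and Vu [23].

The independence of the positions is essential to the method. We do not treat lattice gauge fields, dynamical quarks, or the mixed correlations of [3] at imaginary chemical potential.

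## 2 Statement of results

### 2.1 The model

Fix $d\ge1$ and $\alpha>d$. Let $f:\mathbb R^d\to(0,\infty)$ be even, with $\log f$ Lipschitz, $\int f=1$, and
$$c(1+|x|)^{-\alpha}\le f(x)\le C(1+|x|)^{-\alpha}.\tag{2.1}$$
Let $\mathbb T=\mathbb R^d/L\mathbb Z^d$ and $V=L^d$, and write $\langle\phi\rangle=V^{-1}\int_{\mathbb T}\phi$. On $\mathbb T$ we replace $f$ by its periodization and keep the name $f$. It has the same properties, with $|x|$ the torus distance. Constants $c,C>0$ never depend on $L$.

Fix an integer $\nu\ge0$ and let $V=n$. The overlap matrix is the $n\times(n+\nu)$ matrix
$$\Phi_{ij}=\sqrt{f(x_i-y_j)}\,g_{ij}.\tag{2.2}$$
The $x_i,y_j$ are uniform in $\mathbb T$, the $g_{ij}$ are standard complex Gaussians, and all these variables are independent. Any other density or overlap strength reduces to this one by a change of units. We denote the singular values of $\Phi$ by $\lambda_1\le\dots\le\lambda_n$.

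### 2.2 Exact solution

Our first result allows more general profiles. Let $f_1,\dots,f_N$ be positive continuous functions on $\mathbb T$. Let $X$ be a matrix with independent rows distributed as $\xi=(\sqrt{f_j(x)}\,g_j)_{j=1}^N$, with $x$ uniform. For $m\ge0$ and $\psi\in\mathbb C^N\setminus\{0\}$ put
$$Z_\psi=m+\sum_j|\psi_j|^2f_j,\qquad W_j(\psi)=|\psi_j|^2\Big(m+\int_{\mathbb T}\frac{f_j}{Z_\psi}\Big).\tag{2.3}$$

**Theorem 2.1.** (Exact laws)

(a) *Let $m=0$, let $X$ have $N-1$ rows, and let $\psi$ span its kernel. Then $W(\psi)$ is uniformly distributed on the simplex $\{w\ge0:\sum_jw_j=V\}$.*

(b) *Let $m>0$, and let the number of rows be Poisson with mean $V$. Given $X$, let $\psi$ be a centred complex Gaussian vector with covariance $m(X^*X+m^2)^{-1}$. Then the $W_j(\psi)$ are independent exponential variables of mean one.*

Take $f_j=f(\cdot-y_j)$ and $\mu=\sum_jW_j\delta_{y_j}$. Then (2.3) says that $Z=Z_\psi$ solves the Schrödinger system
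$$Z=m+f*(\mu/\tilde Z),\qquad \tilde Z=m+f*(1/Z),\tag{2.4}$$
and that $|\psi_j|^2=W_j/\tilde Z(y_j)$.

In infinite volume $\mu$ becomes $\sum_jw_j\delta_{y_j}$, where $(y_j)$ is a Poisson process of intensity one on $\mathbb R^d$ and the $w_j$ are independent exponentials of mean one. We call a positive solution of (2.4) for this $\mu$ *admissible* if $(\mu,Z)$ is stationary and $\mathbb E[Z(0)+Z(0)^{-1}]<\infty$.

### 2.3 Classification into cases and the condensate

Put $\sigma=\alpha-d$. As $\omega\to0$, the function $1-\hat f(\omega)=\int(1-\cos\omega\cdot x)f(x)\,dx$ has order $|\omega|^\sigma$, $|\omega|^2\log(1/|\omega|)$ or $|\omega|^2$, according as $\sigma<2$, $\sigma=2$ or $\sigma>2$. We say that we are in **Case I** if
$$\int_{|\omega|<1}\frac{d\omega}{(1-\hat f(\omega))^2}<\infty,\tag{2.5}$$
and in **Case II** otherwise. This gives the following phase diagram.

| Dimension | Case I | Case II |
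|---|---|---|
| $d\le3$ | $d<\alpha<3d/2$ | $\alpha\ge3d/2$ |
| $d=4$ | $4<\alpha\le6$ | $\alpha>6$ |
| $d\ge5$ | all $\alpha>d$ | none |

The physical exponent $\alpha=2d-2$ belongs to Case I for every $d\ge3$.

**Theorem 2.2.** (Chiral condensate) *For every $m>0$ the limit*
$$\Sigma(m)=\lim_{n\to\infty}\frac mn\,\mathbb E\operatorname{Tr}(\Phi^*\Phi+m^2)^{-1}$$
*exists and is independent of $\nu$.*

(a) *In Case I, the system (2.4) with $m=0$ has a unique admissible solution for which the averages of $\log Z$ over large balls tend to zero in probability. Moreover,*
$$\Sigma:=\lim_{m\downarrow0}\Sigma(m)=\sqrt{\mathbb EZ(0)\,\mathbb EZ(0)^{-1}}\in[1,\infty).\tag{2.6}$$

(b) *In Case II, $\Sigma(m)\to\infty$ as $m\downarrow0$.*

The number $\Sigma$ is the condensate of Banks and Casher [4]. It is a macroscopic quantity, since the volume is sent to infinity first.

### 2.4 Hard edge universality

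Let $\mathsf b_1<\mathsf b_2<\cdots$ be the points of the determinantal process on $(0,\infty)$ with kernel
$$\frac{J_\nu(\sqrt x)\sqrt y\,J_\nu'(\sqrt y)-\sqrt x\,J_\nu'(\sqrt x)J_\nu(\sqrt y)}{2(x-y)}.$$
The following is our main result.

**Theorem 2.3.** (Universality and delocalization) *Assume Case I, let $\Sigma$ be given by (2.6), and fix $k\ge1$.*

(a) *As $n\to\infty$,*
$$\big((2\Sigma V\lambda_1)^2,\dots,(2\Sigma V\lambda_k)^2\big)\to(\mathsf b_1,\dots,\mathsf b_k)\quad\text{in distribution}.$$

(b) *Let $v$ be a unit left or right singular vector for $\lambda_k$. For every finite $p\ge2$, the sequence $n^{-1}\sum_i|\sqrt n\,v_i|^p$ is tight. In particular, $\mathbb P(\|v\|_\infty\le n^{-1/2+\varepsilon})\to1$ for every $\varepsilon>0$.*

For $\nu=0$, part (a) gives $\mathbb P(\Sigma V\lambda_1>t)\to e^{-t^2}$.

### 2.5 Organization of the paper

Theorem 2.1 is proved in Section 3. Section 4 contains the main estimates, which control (2.4) at $m=0$ uniformly in the volume. In Section 5 we pass to infinite volume and prove Theorem 2.2. Theorem 2.3 is proved in Section 6.

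## 3 Proof of Theorem 2.1

### 3.1 Preliminary lemma

Put $t_j=\log|\psi_j|^2$ and $\varphi=m\sum_j|\psi_j|^2+\int\log Z_\psi$. Then $W=\nabla_t\varphi$.

**Lemma 3.1.** *Regard $W$ as a function of $(|\psi_j|^2)_j\in[0,\infty)^N$. For $m>0$ it is a homeomorphism of this orthant. For $m=0$ it induces a homeomorphism from the rays of the orthant onto the simplex. In both cases it preserves faces and is a diffeomorphism between the interiors.*

*Proof.* If $m=0$, we take $t$ modulo constant vectors. The Hessian of $\varphi$ in $t$ is positive definite. We have $\varphi\ge m\sum_je^{t_j}+V\log m$ if $m>0$, and $\varphi-V\max_jt_j$ is bounded if $m=0$. Hence $\varphi-w\cdot t$ tends to infinity at infinity for every interior point $w$. So $W$ is a diffeomorphism between the interiors. The same argument applies on each face. Thus $W$ is a continuous proper bijection. ∎

It follows that (2.4) has a unique solution on $\mathbb T$ for every finitely supported $\mu$. If $m=0$, we require $\mu(\mathbb T)=V$ and normalize by $\langle\log Z\rangle=0$. The solution is continuous in the weights of $\mu$, and smooth where they are positive.

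To a solution we associate $u=\log Z$ and the kernels
$$q(y,x)=\frac{f(x-y)}{Z(x)\tilde Z(y)},\qquad K(x,x')=\int q(y,x)q(y,x')\,\mu(dy).$$
The system (2.4) reads
$$\int q(y,x)\,\mu(dy)=1-\frac m{Z(x)},\qquad\int q(y,x)\,dx=1-\frac m{\tilde Z(y)}.\tag{3.1}$$
So $K$ is symmetric, $0\le K\le1$ on $L^2(\mathbb T)$, and $K$ is Markov if $m=0$.

When the weights vary, the second equation in (2.4) shows that $\log\tilde Z(y)$ has derivative $-\int q(y,x)\dot u(x)\,dx$. The first equation then gives
$$(1-K)\dot u=\int q(y,\cdot)\,\dot\mu(dy).\tag{3.2}$$

### 3.2 Proof of Theorem 2.1(a)

Fix $x$ and $a>0$, and put $Z=a+\sum_jf_j(x)|\psi_j|^2$. The weight $e^{-|\xi\psi|^2/a}$ changes the inverse covariance of $\xi$ by a matrix of rank one. Therefore
$$\mathbb Ee^{-|\xi\psi|^2/a}=\frac aZ,\qquad
\mathbb E\big[\bar\xi_j\xi_ke^{-|\xi\psi|^2/a}\big]=\frac aZ\Big(f_j\delta_{jk}-\frac{f_jf_k\psi_j\bar\psi_k}Z\Big)=a\,\frac{\partial^2\log Z}{\partial\bar\psi_j\partial\psi_k}.\tag{3.3}$$
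In the coordinates $\psi_j=e^{t_j/2+i\theta_j}$ we also have
$$\det(\bar\partial\partial\varphi)\prod_j\frac{d^2\psi_j}\pi=\det(\nabla_t^2\varphi)\prod_j\frac{dt_j\,d\theta_j}{2\pi}=\prod_j\frac{dW_j\,d\theta_j}{2\pi}.\tag{3.4}$$

Write $X=(X_0,\eta)$ and $\psi=(z,1)$, so that $z=-X_0^{-1}\eta$. Given $X_0$ and the row positions $x_i$, the density of $z$ is
$$|\det X_0|^2\prod_i\frac{e^{-|(X_0z)_i|^2/f_N(x_i)}}{\pi f_N(x_i)}.$$
We average over the rows with Andréief's identity, and apply (3.3) to the first $N-1$ coordinates with $a=f_N(x)$. The density of $z$ becomes $(N-1)!\,(\pi V)^{1-N}\det(\bar\partial_z\partial_z\varphi)$. By (3.4) and Lemma 3.1, $(W_1,\dots,W_{N-1})$ has constant density on the simplex. ∎

### 3.3 Proof of Theorem 2.1(b)

The density of $\psi$ is
$$\pi^{-N}e^{-m|\psi|^2}\,\mathbb E\big[\det(m+X^*X/m)\,e^{-|X\psi|^2/m}\big].$$
The rows form a Poisson process. The weight $e^{-|X\psi|^2/m}$ has mean $\exp(-\int(1-m/Z_\psi))$. After normalization, it turns the rows into a Poisson process whose intensity is multiplied by $e^{-|\xi\psi|^2/m}$.

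For a Poisson process of rows, the mean of each principal minor of $X^*X$ is the corresponding minor of $\mathbb EX^*X$. This follows from the Cauchy–Binet, Mecke and Andréief formulas; see also [7]. By (3.3), the density of $\psi$ is therefore
$$\pi^{-N}\exp\Big(-m|\psi|^2-\int(1-m/Z_\psi)\Big)\det(\bar\partial\partial\varphi)=\pi^{-N}e^{-\sum_jW_j}\det(\bar\partial\partial\varphi).$$
The claim follows from (3.4) and Lemma 3.1. ∎

## 4 Analysis of the Schrödinger system at zero mass

In this section we assume Case I and $m=0$. We let $L$ be large, with $V/2\le N\le2V$, and put
$$\mu=\Lambda\sum_{j=1}^Nw_j\delta_{y_j},\qquad\Lambda=\frac V{w_1+\dots+w_N}.\tag{4.1}$$
Here the $y_j$ are uniform, the $w_j$ are exponential of mean one, and all are independent. The vector $(\Lambda w_j)$ is uniform on the simplex and independent of $\Lambda$. We write $\|\cdot\|_p$ for spatial norms and $\|F\|_{(p)}=(\mathbb E|F|^p)^{1/p}$.

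### 4.1 Ellipticity

From (2.1) we obtain
$$f(a+b)\ge cf(a)f(b),\tag{4.2}$$
$$f(a)f(b)\le Cf(a+b)\big(f(a)+f(b)\big).\tag{4.3}$$
The second bound is a form of the 3G inequality of potential theory. It holds because $|a+b|\le2\max(|a|,|b|)$. Put
$$\gamma=\frac{(f^4*\mu)^{1/2}}{1+f*\mu},\qquad D(x)=\sum_jf(x-y_j),\qquad B(x)=\sum_jq(y_j,x).$$
The next lemma is deterministic. Its key point is (d), which bounds $K$ from below without reference to the unknown $Z$.

**Lemma 4.1.** *The following bounds hold for every $\mu$ of mass $V$ supported on the $y_j$.*

(a) $|u(x)-u(x')|\le C+\alpha\log(1+|x-x'|)$, *and likewise for* $\log\tilde Z$.

(b) $cL^{-2\alpha}\le q(y,x)\le C$, *and likewise for* $K(x,x')$.

(c) $c\le Z\tilde Z\le C(1+f*\mu)$.

(d) $K(x,x')\ge cf(x-x')\gamma(x)\gamma(x')$.

(e) $B(x)\le CD(x)+C\int q(y,x)D(y)\,\mu(dy)$.

*Proof.* Part (a) follows from (4.2), since $Z$ and $\tilde Z$ are convolutions of $f$ with positive measures.

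Restricting the integral for $\tilde Z(y)$ to the unit ball around $x$ gives $\tilde Z(y)\ge cf(x-y)/Z(x)$. This proves $q\le C$ and the lower bound in (c). Also $Z(x)\tilde Z(y)\le\max Z/\min Z\le CL^\alpha$, which gives the lower bound for $q$. The bounds pass to $K$ by (3.1).

By (4.3) and (3.1),
$$\begin{aligned}Z(x)\tilde Z(x)&=\iint\frac{f(x-y)f(x'-x)}{\tilde Z(y)Z(x')}\,\mu(dy)\,dx'\\&\le C\iint\big(f(x-y)+f(x'-x)\big)q(y,x')\,\mu(dy)\,dx'=C\big(f*\mu(x)+1\big).\end{aligned}$$
This completes (c).

For (d), use $f(x'-y)\ge cf(x'-x)f(x-y)$ and $\tilde Z(y)\le C\tilde Z(x)/f(x-y)$. With (c) these give
$$K(x,x')\ge cf(x-x')\frac{f^4*\mu(x)}{Z(x)Z(x')\tilde Z(x)^2}\ge cf(x-x')\frac{Z(x)}{Z(x')}\gamma(x)^2.$$
Interchange $x$ and $x'$ and take the geometric mean of the two bounds. The ratio $Z(x)/Z(x')$ cancels.

Finally, $1/\tilde Z(y_j)\le CZ(y_j)$. So (2.4) and (4.3) give
$$q(y_j,x)\le C\int\frac{f(x-y_j)f(y_j-y)}{Z(x)\tilde Z(y)}\,\mu(dy)\le C\int\big(f(x-y_j)+f(y_j-y)\big)q(y,x)\,\mu(dy).$$
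Summing over $j$ proves (e). ∎

Independence gives $\mathbb Ee^{tD(0)}\le\exp(Ce^{Ct})$ for $t\ge0$, and the same bound holds for $D(y_1)$. Taking $t=c\log p$ shows that both variables have $L^p$ norm at most $Cp/\log p$. By (e), Jensen's inequality and (3.1),
$$\langle B^p\rangle\le C^p\Big(\langle D^p\rangle+V^{-1}\int D^p\,d\mu\Big).$$
The last term has mean $\mathbb ED(y_1)^p$. By stationarity we conclude that
$$\|B(0)\|_{(p)}\le Cp/\log p,\qquad p\ge2.\tag{4.4}$$

### 4.2 Heat kernel estimates

We first fix a time scale. If $(d,\alpha)=(4,6)$, let $T(r)=r^2/\log r$. Otherwise choose $\vartheta$ with $\min(\sigma,2)<\vartheta<d/2$ and let $T(r)=r^\vartheta$. In both cases
$$\sum_{r=R,2R,4R,\dots}T(r)^2r^{-d}\le\frac C{\log R}.\tag{4.5}$$

Fix a small $\varepsilon>0$ and a large $r_0$. For $r_0\le r\le L/2$, divide $\mathbb T$ into equal cubes of side $\ell\in[r^\varepsilon,2r^\varepsilon]$. We shift this grid by an independent uniform vector, so that everything remains stationary. A cube $Q$ is *good* if
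$$\inf_Q\gamma\ge c_0\ell^{-2\alpha-d}\qquad\text{and}\qquad\int_Q\gamma\ge c_0\ell^d.$$

For small $c_0$, a cube is good with probability at least $1-Ce^{-c\ell^d}$. Indeed, the following three statements hold with such a probability.

1. We have $1/4\le\Lambda\le4$.
2. We have $\sum_jw_j(f*1_Q)(y_j)\le6\ell^d$. This is because $0\le f*1_Q\le1$, so the exponential of half the sum has mean at most $(1+\ell^d/V)^N\le e^{2\ell^d}$.
3. Among $\lfloor\ell\rfloor^d$ disjoint unit cubes in $Q$, a fixed positive fraction contain a point $y_j$ with $w_j\ge1$. This follows from a union bound, since $k$ given unit cubes contain no such point with probability at most $e^{-k/6}$.

They imply $\int_Qf*\mu\le24\ell^d$. They also imply $f*\mu\le C\ell^d$ and $f^4*\mu\ge c\ell^{-4\alpha}$ on $Q$. By Markov's inequality, $\gamma\ge c$ on a fixed fraction of $Q$. So $Q$ is good.

Let $\Omega_r$ be the set of $x$ such that every cube meeting the ball of radius $3r$ around $x$ is good. Let $\mathcal G$ be the event that $\Omega_{L/2}=\mathbb T$. Then
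$$\mathbb P(0\notin\Omega_r)\le Ce^{-cr^{\varepsilon d}},\qquad\mathbb P(\mathcal G^c)\le Ce^{-cL^{\varepsilon d}}.\tag{4.6}$$
Put $K_r=1_{\Omega_r}K1_{\Omega_r}$ and
$$\mathcal E(\phi)=\int\phi\,(1-K)\phi=\frac12\iint K(x,x')\,|\phi(x)-\phi(x')|^2\,dx\,dx'.$$

**Lemma 4.2.** *There is a constant $C_1$ such that, with $s_r=2\lceil C_1T(r)\rceil$,*
$$\|K_r^{s_r/2}\|_{1\to2}\le Cr^{-d/2},\qquad\|K_r^{s_r}\|_{1\to\infty}\le Cr^{-d}.\tag{4.7}$$
*On $\mathcal G$, every $\phi$ with mean zero satisfies*
$$\|\phi\|_2^2\le CT(L)\,\mathcal E(\phi).\tag{4.8}$$

*Proof.* We use the method of Nash [16]. Let $\phi$ be supported in $\Omega_r$. On each cube, let $\bar\phi$ be the $\gamma$-weighted mean of $\phi$. Jensen's inequality and Lemma 4.1(d) give
$$\|\phi-\bar\phi\|_2^2\le C\ell^{3\alpha}\mathcal E(\phi),\qquad
\iint_{|x-x'|\le r}\frac{|\bar\phi(x)-\bar\phi(x')|^2}{(\ell+|x-x'|)^\alpha}\,dx\,dx'\le C\mathcal E(\phi).\tag{4.9}$$
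Only good cubes contribute to these expressions. The first bound uses both conditions for a good cube, and the second uses only $\int_Q\gamma\ge c_0\ell^d$.

The double integral in (4.9) is a quadratic form with Fourier multiplier
$$2\int_{|z|\le r}(1-\cos\omega\cdot z)(\ell+|z|)^{-\alpha}\,dz.$$
Let $\sqrt r\le\rho\le r$ and $|\omega|\ge1/\rho$. Each shell $a/2\le|z|\le a$ with $\ell\le a\le\rho$ contributes at least $ca^{2-\sigma}\rho^{-2}$. Summing over dyadic shells bounds the multiplier below by $c\rho^{-\sigma}$, $c\rho^{-2}\log(\rho/\ell)$ or $c\ell^{2-\sigma}\rho^{-2}$, according as $\sigma<2$, $\sigma=2$ or $\sigma>2$. For small $\varepsilon$ this is at least $c/T(\rho)$, and also $\ell^{3\alpha}\le CT(\rho)$.

Let $\Pi$ be the projection onto the frequencies $|\omega|<1/\rho$. Then $\|\Pi\phi\|_2^2\le C\rho^{-d}\|\phi\|_1^2$, and
$$\|\phi\|_2\le\|\Pi\phi\|_2+\|(1-\Pi)\bar\phi\|_2+\|\phi-\bar\phi\|_2.$$
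Hence
$$\|\phi\|_2^2\le CT(\rho)\,\mathcal E(\phi)+C\rho^{-d}\|\phi\|_1^2.\tag{4.10}$$
If $\rho=r=L/2$ and $\phi$ has mean zero, then $\Pi\phi=0$. This proves (4.8).

Now let $\|\phi\|_1\le1$ and $a_s=\|K_r^s\phi\|_2^2$. Lemma 4.1(b) gives $a_1\le C$, and $0\le K\le1$ gives $a_{s+1}\le a_s-\mathcal E(K_r^s\phi)$. By (4.10), $a_s$ decreases by a factor $1-c/T(\rho)$ at each step as long as $a_s\ge2C\rho^{-d}$. Apply this with $\rho=\sqrt r,2\sqrt r,\dots,r$. We reach $a_s\le2Cr^{-d}$ within
$$CT(\sqrt r)\log r+C\sum_\rho T(\rho)\le C_1T(r)$$
steps. This is the first bound in (4.7), and the second follows by duality. ∎

**Lemma 4.3.** *Let $r_0\le R\le L/2$ and $2\le p\le(\log R)^2$. Let $H$ be a deterministic function with $0\le H\le CR^{-d}$ and $\int H\le C$. If $h$ is a random function with $|h|\le H$ and $\int h=0$, then*
$$\sum_{s\ge0}(s+1)\,\big\|\,\|K^sh\|_\infty\big\|_{(p)}\le\frac C{\log R}.$$

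*Proof.* The norm $\|K^sh\|_\infty$ is nonincreasing in $s$ and is at most $CR^{-d}$. For $R\le r\le L/2$ put
$$\delta_r=\|K^{s_r}H-K_r^{s_r}H\|_1\le\min\Big(C,\ \sum_{s\le s_r}\int_{\Omega_r^c}K^sH\Big).$$
The kernel $K$ preserves Lebesgue measure. So stationarity gives $\mathbb E\,K^s1_{\Omega_r^c}(x)=\mathbb P(0\notin\Omega_r)$ for every $x$. By (4.6) and $p\le(\log r)^2$, we get $\|\delta_r\|_{(p)}\le Cr^{-d}$. By (4.7) and Lemma 4.1(b),
$$\|K^{s_r+1}h\|_\infty\le Cr^{-d}+C\delta_r.$$
Together with (4.5), this bounds the sum over $s\le s_{L/2}$.

Let $s>s_{L/2}$. On $\mathcal G$, (4.7) and (4.8) give
$$\|K^sh\|_\infty\le CL^{-d}\big(1-c/T(L)\big)^{s-s_{L/2}}.$$
These terms contribute at most $CT(L)^2L^{-d}$. On $\mathcal G^c$, the lower bound in Lemma 4.1(b) gives $\|K^sh\|_\infty\le C(1-cL^{-2\alpha})^s$. These terms contribute at most $CL^{4\alpha}\mathbb P(\mathcal G^c)^{1/p}\le C/L$. ∎

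### 4.3 Concentration

Let $F$ be a bounded function of the pairs $(y_j,w_j)$. Suppose it is continuous in the weights, smooth where they are positive, and independent of $y_j$ when $w_j=0$. We claim that for $p=2,4,8,\dots$,
$$\|F-\mathbb EF\|_{(p)}\le2p\,\big\|\,|\nabla_wF|\,\big\|_{(p)}.\tag{4.11}$$
No derivatives in the positions occur in this bound.

To prove it, recall from [5] the inequality
$$\int_0^\infty(\phi(w)-\phi(0))^2e^{-w}dw\le4\int_0^\infty\phi'(w)^2e^{-w}dw.$$
Since the value of $F$ at $w_j=0$ does not depend on $y_j$, this bounds the variance of $F$ in the pair $(y_j,w_j)$. Tensorization gives $\operatorname{Var}F\le4\,\mathbb E|\nabla_wF|^2$. For $p\ge4$, apply this to $|F-\mathbb EF|^{p/2}$ and use Hölder's inequality. The result is
$$\|F-\mathbb EF\|_{(p)}^2\le\|F-\mathbb EF\|_{(p/2)}^2+p^2\big\|\,|\nabla_wF|\,\big\|_{(p)}^2.$$
Iteration proves (4.11).

Let $u_R$ denote the average of $u$ over the ball $B_R$ of radius $R$ around $0$.

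**Proposition 4.4.**

(a) *We have $\mathbb Eu_R^2\le C/\log R$ for $r_0\le R\le L/2$.*

(b) *We have $\mathbb Ee^{p|u(0)|}\le C_p$ for every $p>0$.*

(c) *If $\phi$ is smooth with bounded derivative, then $\operatorname{Var}\langle\phi(u)\rangle\le C_\phi/\log L$.*

*Proof.* Let $F$ be $u_R$ or $\langle\phi(u)\rangle$. In the second case put $R=L/2$. Since $\langle\dot u\rangle=0$, we have $\dot F=\int h\dot u$, with
$$h=\frac{1_{B_R}}{|B_R|}-\frac1V\qquad\text{or}\qquad h=\frac{\phi'(u)-\langle\phi'(u)\rangle}V.$$
Both functions satisfy the assumptions of Lemma 4.3.

Put $g=\sum_{s\ge0}K^sh$. By (3.2), $(1-K)\partial_{w_j}u=\Lambda\,(q(y_j,\cdot)-1/V)$. Hence $\partial_{w_j}F=\Lambda\int q(y_j,x)g(x)\,dx$, and Jensen's inequality gives
$$|\nabla_wF|^2\le\Lambda^2\int g^2B\le2\Lambda^2\sum_{s\ge0}\|K^sh\|_\infty\sum_{s'\le s}\int H\,K^{s'}B.$$
By stationarity, $\mathbb E(K^{s'}B(x))^p=\mathbb E\langle(K^{s'}B)^p\rangle\le\mathbb E\langle B^p\rangle$. So by (4.4), each integral $\int HK^{s'}B$ has $L^p$ norm at most $Cp/\log p$. The factor $\Lambda$ is independent of the other factors, and $\|\Lambda\|_{(p)}\le C$ for $p\le N/2$. Hölder's inequality, Lemma 4.3 and (4.11) now give
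$$\|F-\mathbb EF\|_{(p)}\le Cp\,\Big(\frac p{\log p\,\log R}\Big)^{1/2}\tag{4.12}$$
for powers of two $p\le(\log R)^2$. Stationarity gives $\mathbb Eu_R=0$, so $p=2$ proves (a) and (c).

Fix $A\ge1$ and choose $p$ between $A\log R$ and $2A\log R$. Because of the factor $\log p$, the right side of (4.12) is $o(\log R)$. Hence
$$\mathbb P(|u_R|>\log R)\le e^{-p}\le R^{-A}$$
once $R$ exceeds a constant depending on $A$. By Lemma 4.1(a),
$$\mathbb P\big(|u(0)|>(\alpha+2)\log R\big)\le R^{-A}$$
for all large $R\le L/2$. For large $R>L/2$ this event is empty, again by Lemma 4.1(a). Since $A$ is arbitrary, (b) follows. ∎

We also need to know that a few extra atoms have little effect.

**Lemma 4.5.** *Fix $A>0$. Let $\beta$ be any finitely supported positive measure of mass $|\beta|\le A$. Let $u'$ correspond to $\mu'=(1-|\beta|/V)\mu+\beta$. For large $L$, on the event $\mathcal G$ for $\mu$,*
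$$\langle|u'-u|^2\rangle\le C_AT(L)^2/V,$$
*and the right side tends to zero.*

*Proof.* Along $\mu_t=(1-t)\mu+t\mu'$ we have $\mu_t\ge\mu/2$ and $f*\mu_t\le f*\mu+CA$. So $\gamma_t\ge c_A\gamma$, and the proof of (4.8) applies to $\mu_t$ with a constant depending on $A$. By Lemma 4.1(b) and (3.1), the right side of (3.2) has $L^2$ norm at most $CA$. Therefore $\|\dot u\|_2\le C_AT(L)$. Integrate over $t$. ∎

## 5 The chiral condensate

### 5.1 The infinite-volume limit

For a stationary field $\phi$ we write $\mathbb E\phi=\mathbb E\phi(0)$ and $\mathbb E_\mu\phi=\mathbb E\int_{[0,1]^d}\phi\,d\mu$. For any solution of (2.4), $\log Z$ and $\log\tilde Z$ are Lipschitz with the same constant as $\log f$. For a stationary solution, taking means in (2.4) gives
$$\mathbb EZ=m+\mathbb E_\mu\tilde Z^{-1},\qquad\mathbb E\tilde Z=m+\mathbb EZ^{-1}.\tag{5.1}$$
In particular, $\mathbb E|\log Z|$ and $\mathbb E_\mu|\log\tilde Z|$ are finite for admissible solutions.

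We use the mass transport principle, as in stationary optimal transport [12]. It states that a diagonally stationary random measure on $\mathbb R^d\times\mathbb R^d$ gives the same mean mass to $[0,1]^d\times\mathbb R^d$ and to $\mathbb R^d\times[0,1]^d$. Applied to (3.1), it shows that
$$\mathbb EZ^{-1}=\mathbb E_\mu\tilde Z^{-1}\qquad\text{if }m>0.\tag{5.2}$$

Let $Z,Z'$ be jointly stationary admissible solutions for the same $\mu$, with masses $m,m'$. Put $a=\log(Z/Z')$ and $b=\log(\tilde Z/\tilde Z')$, so that $q'(y,x)=q(y,x)e^{a(x)+b(y)}$. Define
$$\mathcal D=\mathbb E\int q(y,0)\big(e^{a(0)+b(y)}-1\big)\big(a(0)+b(y)\big)\,\mu(dy)\ge0.$$
The integrand is $(q'-q)(a+b)$. We evaluate the term with $a$ by (3.1), and the term with $b$ by mass transport and (3.1). This gives
$$\mathcal D=\mathbb E\Big[a\Big(\frac mZ-\frac{m'}{Z'}\Big)\Big]+\mathbb E_\mu\Big[b\Big(\frac m{\tilde Z}-\frac{m'}{\tilde Z'}\Big)\Big].\tag{5.3}$$

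**Proposition 5.1.**

(a) *For $m>0$ there is a unique admissible solution $Z_m$. It is the local limit in law of the solutions on $\mathbb T$ for a unit Poisson process with exponential weights.*

(b) *In Case I there is a unique admissible solution for $m=0$ with $u_R\to0$ in probability. It is the local limit in law of the solutions for (4.1) with $N/V\to1$. All positive and negative moments of $Z(0)$ are finite.*

*These solutions are functions of $\mu$, and hence ergodic.*

*Proof.* Extend the solutions on $\mathbb T$ periodically. The means $\mathbb EZ$ and $\mathbb EZ^{-1}$ are bounded uniformly in $L$. For $m>0$ this follows from $Z,\tilde Z\ge m$, and for $m=0$ from Proposition 4.4(b). With the Lipschitz bound, this makes $(\mu,\log Z,\log\tilde Z)$ tight for vague and locally uniform convergence.

By (5.1), the part of either convolution in (2.4) that comes from distances above $\rho$ has mean at most $C\int_{|z|>\rho}f$. So every limit point solves (2.4) and is admissible. For $m=0$, it inherits the bounds of Proposition 4.4(a) and (b).

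For uniqueness, couple two solutions with the same mass so that they are conditionally independent given $\mu$. This coupling is stationary. If $m>0$, both terms on the right of (5.3) are nonpositive, which forces $a=0$. If $m=0$, then $\mathcal D=0$. So $a(x)=-b(y)$ for all $x$ and all atoms $y$, and $a$ is constant in space. The normalization gives $a=0$.

Applying this to two copies of one solution shows that the solution is a function of $\mu$. ∎

### 5.2 Proof of Theorem 2.2(a)

We first show that $\Sigma(m)$ exists, in both cases. By interlacing, adding a row or a column changes $\operatorname{Tr}(\Phi^*\Phi+m^2)^{-1}$ by at most $m^{-2}$. So we may take the numbers of rows and columns to be independent Poisson variables of mean $V$. Theorem 2.1(b) and (5.2) then give
$$\frac mV\,\mathbb E\operatorname{Tr}(\Phi^*\Phi+m^2)^{-1}=\frac1V\,\mathbb E|\psi|^2=\mathbb E_\mu\tilde Z^{-1}=\mathbb EZ^{-1}.$$
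By Proposition 5.1(a) the limit exists, and
$$\Sigma(m)=\mathbb EZ_m^{-1}=\mathbb E_\mu\tilde Z_m^{-1}.\tag{5.4}$$

Now assume Case I, and let $\Sigma_*$ be the square root in (2.6). It is finite, and at least one by the Cauchy–Schwarz inequality. Multiply the massless solution by a constant so that
$$\mathbb EZ^{-1}=\mathbb EZ=\mathbb E_\mu\tilde Z^{-1}=\Sigma_*.$$
Apply (5.3) to this solution and $Z'=Z_m$. We get
$$0\le\mathcal D=-m\,\mathbb E[ae^a/Z]-m\,\mathbb E_\mu[be^b/\tilde Z].\tag{5.5}$$
By (5.4) and Jensen's inequality, each of the two expectations is at least $\Sigma(m)\log(\Sigma(m)/\Sigma_*)$. Hence $\Sigma(m)\le\Sigma_*$ for every $m>0$.

Since $-te^t\le1/e$, (5.5) also gives $\mathcal D\le m\Sigma_*$. The kernel $q$ is positive and does not depend on $m$. So for each cube $Q$, we have $a(x)+b(y)\to0$ on $Q\times Q$ as $m\downarrow0$, in measure with respect to $d\mathbb P\,dx\,\mu(dy)$. By (5.4) and the inequality of arithmetic and geometric means,
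$$\Sigma(m)\ge\frac1{|Q|}\,\mathbb E\Big(\iint_{Q\times Q}e^{a(x)+b(y)}\frac{dx\,\mu(dy)}{Z(x)\tilde Z(y)}\Big)^{1/2}.$$
Fatou's lemma yields
$$\liminf_{m\downarrow0}\Sigma(m)\ge\mathbb E\Big(\frac1{|Q|}\int_Q\frac{dx}Z\cdot\frac1{|Q|}\int_Q\frac{d\mu}{\tilde Z}\Big)^{1/2}.$$
As $Q\uparrow\mathbb R^d$, both averages tend to $\Sigma_*$ by the ergodic theorem. A second use of Fatou's lemma proves (2.6). ∎

### 5.3 Proof of Theorem 2.2(b)

We bound the fluctuations of $u$ from below by its mean linear response, in the spirit of Aizenman and Wehr [1]. We work on $\mathbb T$ with $m>0$ and the Poisson measure $\mu$. Put $S=\mathbb EZ^{-1}$, so that $S\to\Sigma(m)$ as $L\to\infty$. Define functions $\kappa_s\ge0$ by
$$\int\kappa_s\chi=\mathbb E\int\big(K^sq(y,\cdot)\big)(0)\,\chi(y)\,\mu(dy)$$
for test functions $\chi\ge0$.

For $m>0$ we have $\|K\|<1$, so (3.2) gives $\partial_{w_j}u=\sum_sK^sq(y_j,\cdot)\ge0$. Integration by parts in the $w_j$ gives
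$$\int\sum_s\kappa_s\chi=\mathbb E\Big[u(0)\sum_j\chi(y_j)(w_j-1)\Big]\le\|u(0)\|_{(2)}\|\chi\|_2.$$
Since $u^2\le Z+Z^{-1}$, (5.1) and (5.2) imply
$$\Big\|\sum_s\kappa_s\Big\|_2^2\le m+2S.\tag{5.6}$$

Adding an atom to $\mu$ increases $Z$ and decreases $\tilde Z$. By the Harris inequality for Poisson processes [14, Chapter 20], the decreasing variable $1/Z(0)$ and the increasing variable $\int\chi f\,d\mu/\tilde Z$ are negatively correlated. Hence $\kappa_0\le S^2f$. Also $\int\kappa_0=1-mS$ by (3.1). For each frequency $\omega$ of the torus we therefore have
$$1-\operatorname{Re}\hat\kappa_0(\omega)\le e(\omega):=mS+S^2\big(1-\hat f(\omega)\big).$$

The operator $\mathcal P(\phi,\chi)=(\int q\chi\,d\mu,\int q\phi\,dx)$ is a self-adjoint contraction on $L^2(dx)\oplus L^2(\mu)$. So $1-\mathcal P^{2s+1}\le(2s+1)(1-\mathcal P)$. Test this on $(e^{i\omega\cdot x},e^{i\omega\cdot y})$, take expectations, and divide by $2V$. We obtain
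$$\operatorname{Re}\hat\kappa_s(\omega)\ge1-(2s+1)e(\omega).$$
The right side is at least $1/2$ if $t\le s<2t$ and $e(\omega)\le1/(8t)$. The $\kappa_s$ are nonnegative, so (5.6) and Parseval's identity give
$$m+2S\ge\sum_{t=1,2,4,\dots}\Big\|\sum_{t\le s<2t}\kappa_s\Big\|_2^2\ge\frac cV\sum_{\omega:\,e(\omega)<1/8}e(\omega)^{-2}.$$

Suppose that $\Sigma(m)$ stays bounded along a sequence $m\downarrow0$. Let $L\to\infty$, and then let $m\downarrow0$ along this sequence. Fatou's lemma shows that $(1-\hat f)^{-2}$ is integrable near the origin. This is impossible in Case II. ∎

## 6 Proof of Theorem 2.3

We assume Case I and take $m=0$ in (2.3). Let $\zeta$ have the law of $Z(0)/\mathbb EZ(0)$ for the solution in Proposition 5.1(b). All moments of $\zeta^{-1}$ are finite, and by (2.6),
$$\mathbb E\zeta^{-1}=\Sigma^2.\tag{6.1}$$
We write $\operatorname{gm}$ for the geometric mean. Moment bounds in this section hold for all sufficiently large $n$.

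### 6.1 A single zero mode

Let $\psi$ be the null vector of an $(N-1)\times N$ matrix of the form (2.2), where $N/V\to1$. By Theorem 2.1(a), after a normalization of $\psi$ we may write
$$Z_\psi=Z,\qquad|\psi_j|^2=\Lambda w_j/\tilde Z(y_j),\tag{6.2}$$
with $Z$ the solution for (4.1). By Propositions 4.4(c) and 5.1(b), the distribution of $Z(x)$ over uniform $x\in\mathbb T$ converges weakly, in probability, to the infinite-volume law of $Z(0)$.

Since $c/Z\le\tilde Z=f*Z^{-1}$, all positive and negative moments of $\tilde Z(0)$ are bounded. The same holds for $\tilde Z(y_j)$, by exchangeability and the bound
$$\frac1N\sum_j\tilde Z(y_j)^{\pm p}\le C_p\langle\tilde Z^{\pm p}D\rangle.$$
Also $\mathbb E(\operatorname{gm}_jw_j)^{-p}=\Gamma(1-p/N)^N\le C_p$. So (6.2) and Hölder's inequality give
$$\mathbb E\Big(\frac{|\psi_j|^2}{\operatorname{gm}_{j'}|\psi_{j'}|^2}\Big)^p\le C_p\qquad\text{for all }p>0.\tag{6.3}$$

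### 6.2 Several zero modes

From now on $N=n+\nu$.

**Proposition 6.1.** *Fix $k$ and $J$. Let $X$ be an $(N-k)\times N$ matrix of the form (2.2), and let $\Xi$ consist of $J$ further rows. There is an $N\times k$ matrix $\Psi$ whose columns span $\ker X$, with $\Psi^*\Psi=VI$, such that*
$$\Xi\Psi\to\Delta^{1/2}G\quad\text{in distribution}.$$
*Here $G$ is a $J\times k$ standard complex Gaussian matrix, and $\Delta$ is an independent diagonal matrix of $J$ independent copies of $\zeta$.*

*Proof.* Write $X=(\eta_1,\dots,\eta_k,X_0)$. For $z\in\mathbb C^k$ put
$$\Psi_0z=\Big(z,\,-X_0^{-1}\sum_az_a\eta_a\Big),\qquad Z^z=Z_{\Psi_0z},\qquad\Gamma=\Psi_0^*\Psi_0/V.$$
Then $\langle Z^z\rangle=z^*\Gamma z$.

*Step 1: tightness.* Apart from zero entries, $\Psi_0e_a$ is the null vector of $(\eta_a,X_0)$ whose first entry is one. By (6.2) and Proposition 4.4(b), $\langle(Z^{e_a})^2\rangle$ is tight. Since $Z^z\le|z|^2\sum_aZ^{e_a}$, both $\langle(Z^z)^2\rangle$ and $\Gamma$ are tight.

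The upper left $k\times k$ block of the orthogonal projection onto $\ker X$ is $\Gamma^{-1}/V$. The columns of $X$ are exchangeable, so $\mathbb E\operatorname{Tr}\Gamma^{-1}=Vk^2/N$. Thus $\Gamma^{-1}$ is tight as well.

*Step 2: a fixed direction.* Fix $z\ne0$. Given the positions, $\sum_az_a\eta_a$ is a Gaussian column with profile $f_0=\sum_a|z_a|^2f(\cdot-y_a)$. Apply Theorem 2.1(a) to this column together with $X_0$. It shows that $Z^z$ solves (2.4) for
$$\mu'=\beta+\sum_{j>k}W_j\delta_{y_j}.$$
Here $\beta$ is supported on $y_1,\dots,y_k$ and has mass $W_0$. The vector $(W_0,W_{k+1},\dots,W_N)$ is uniform on the simplex and independent of the $y_j$.

So $W_0$ is tight, and $\mu'=(1-W_0/V)\mu+\beta$, where $\mu$ has the law (4.1) with $N-k$ atoms. Put $u'=\log Z^z-\langle\log Z^z\rangle$. By Lemma 4.5 and Section 6.1, the spatial distribution of $e^{u'}$ converges in probability to the infinite-volume law of $Z(0)$.

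By Step 1, $\langle e^{2u'}\rangle/\langle e^{u'}\rangle^2$ is tight. The Paley–Zygmund inequality then shows that $\langle e^{u'}\rangle$ is tight, and hence so is $\langle e^{2u'}\rangle$. Therefore $\langle e^{u'}\rangle\to\mathbb EZ(0)$ in probability. So the spatial distribution of $Z^z/\langle Z^z\rangle$ converges to the law of $\zeta$, and
$$\langle e^{-Z^z}\rangle-\mathbb E_\zeta\,e^{-\zeta z^*\Gamma z}\to0\quad\text{in probability}.\tag{6.4}$$

*Step 3: all directions.* For each $x$, the map $z\mapsto Z^z(x)^{1/2}$ is a seminorm. So both terms in (6.4) are Lipschitz in $z$, with the tight constant $C\|\Gamma\|^{1/2}$. Hence (6.4) holds uniformly on compact sets. Since $\Gamma^{-1}$ is tight, we may substitute $\Gamma^{-1/2}z$ for $z$.

Put $\Psi=\Psi_0\Gamma^{-1/2}$. A row $\xi$ of $\Xi$ then satisfies
$$\mathbb E\big[e^{2i\operatorname{Re}(\xi\Psi z)}\,\big|\,X,(y_j)\big]=\langle e^{-Z_{\Psi z}}\rangle\to\mathbb Ee^{-\zeta|z|^2}\quad\text{in probability}.$$
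The limit is the characteristic function of $\sqrt\zeta$ times a standard complex Gaussian vector. The rows of $\Xi$ are conditionally independent, so the proposition follows. ∎

### 6.3 Corners of the inverse

Put $M=n^{-1}(\Phi\Phi^*)^{-1}$, and let $M_{[J]}$ be its upper left $J\times J$ corner. Let $\Xi$ consist of the first $J$ rows of $\Phi$ and $X$ of the others, so that $k=J+\nu$. The Schur complement formula and Proposition 6.1 give
$$M_{[J]}=(\Xi\Psi\Psi^*\Xi^*)^{-1}\to\Delta^{-1/2}(GG^*)^{-1}\Delta^{-1/2}\quad\text{in distribution}.\tag{6.5}$$

A superscript $\circ$ will refer to the mean-field model with $f\equiv1/V$. There $M^\circ_{[J]}$ has exactly the law of $(GG^*)^{-1}$, for every $n\ge J$.

Corners of fixed size would not detect a localized mode. The next lemma excludes such modes. Complete $\Phi$ to a square matrix $\hat\Phi$ by $\nu$ further rows of the same kind, and put
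$$Y=\hat\Phi^{-1},\qquad\Theta=\operatorname{gm}_{j,i}|Y_{ji}|^2.$$

**Lemma 6.2.** *The variable $\Theta$ is tight. For every $p>0$,*
$$\mathbb E(|Y_{ji}|^2/\Theta)^p\le C_p,\qquad\mathbb E(M_{ii}/\Theta)^p\le C_p.$$
*The same holds in the mean-field model.*

*Proof.* Column $i$ of $Y$ is a null vector of $\hat\Phi$ with row $i$ removed. Row $j$ of $Y$ is a null vector of $\hat\Phi^T$ with row $j$ removed. Moreover $\hat\Phi^T$ has the same law as $\hat\Phi$. By (6.3), all moments of
$$A_{ji}=\frac{|Y_{ji}|^2}{\operatorname{gm}_{j'}|Y_{j'i}|^2},\qquad A'_{ji}=\frac{|Y_{ji}|^2}{\operatorname{gm}_{i'}|Y_{ji'}|^2}$$
are bounded. The identity $|Y_{ji}|^2/\Theta=A_{ji}\operatorname{gm}_{j'}A'_{j'i}$ and Hölder's inequality give the first bound.

The number $nM_{ii}$ is the inverse squared distance from row $i$ of $\Phi$ to the span of the other rows. Adding rows decreases this distance. So $nM_{ii}\le\sum_j|Y_{ji}|^2$, which gives the second bound.

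Finally, let $\psi$ be the null vector of $\hat\Phi$ without its row $\xi_i$. Then $\sum_j|Y_{ji}|^2=|\psi|^2/|\xi_i\psi|^2$. This has the law of $V\langle Z\rangle/(Z(x)|g|^2)$, where $x$ is uniform, $g$ is a standard complex Gaussian, and both are independent of $Z$. By the inequality of arithmetic and geometric means and Proposition 4.4(b),
$$\mathbb E\Theta^{1/2}\le\mathbb E\Big(\frac1N\sum_j|Y_{j1}|^2\Big)^{1/2}\le C.$$

In the mean-field model, (6.2) holds with $Z=\tilde Z=1$, and the same proof applies. ∎

### 6.4 Proof of Theorem 2.3(a)

For $l\ge1$ put
$$\tau_l=\sum_k(n\lambda_k)^{-2l}=n^{-l}\operatorname{Tr}M^l.$$
This is the average of the cyclic product $M_{i_1i_2}\cdots M_{i_li_1}$ over all $l$-tuples of indices. Let $\tau_{l,J}$ be the average over the tuples of distinct indices in $\{1,\dots,J\}$.

Since $|M_{ii'}|^2\le M_{ii}M_{i'i'}$, Lemma 6.2 shows that every cyclic product divided by $\Theta^l$ is bounded in $L^2$. The law of $(M,\Theta)$ is invariant under permutations of the indices. So the $L^2$ inner product of two such normalized products has one common value whenever all $2l$ indices are distinct.

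Expand $\mathbb E|\tau_l-\tau_{l,J}|^2\Theta^{-2l}$ into four averages. In each of them, the indices fail to be distinct for a fraction $O(1/J)$ of the terms. The common value cancels, and we get
$$\mathbb E\big[|\tau_l-\tau_{l,J}|^2\,\Theta^{-2l}\big]\le C_l/J.\tag{6.6}$$
The same bound holds in the mean-field model.

Let $\tilde\tau_{l,J}$ be the average over distinct indices for the matrix $\Delta^{-1/2}M^\circ_{[J]}\Delta^{-1/2}$, with $\Delta$ independent of the mean-field model. By (6.5), $\tau_{l,J}$ converges in law to $\tilde\tau_{l,J}$, jointly in $l\le J$.

In $\tilde\tau_{l,J}$, each cyclic product of $M^\circ$ is multiplied by $\prod_a\zeta_{i_a}^{-1}$. By (6.1) these factors have mean $\Sigma^{2l}$. They have finite variance and are independent for disjoint tuples. Hence
$$\mathbb E\big[|\tilde\tau_{l,J}-\Sigma^{2l}\tau^\circ_{l,J}|^2\,(\Theta^\circ)^{-2l}\big]\le C_l/J.\tag{6.7}$$

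The variables $\Theta$ and $\Theta^\circ$ are tight. Let $n\to\infty$ and then $J\to\infty$ in (6.6) and (6.7). It follows that $(\Sigma^{-2l}\tau_l)_{l\ge1}$ and $(\tau_l^\circ)_{l\ge1}$ have the same limits in law along subsequences.

These are the power sums of the nonincreasing sequences $((\Sigma n\lambda_k)^{-2})_k$ and $((n\lambda_k^\circ)^{-2})_k$. The sums of both sequences are tight by Lemma 6.2, and the $k$-th term is at most the sum divided by $k$. So the sequences are tight in the product topology, and their power sums with $l\ge2$ pass to any limit. These power sums determine a nonnegative nonincreasing summable sequence. Therefore the two sequences have the same limits in law.

For the mean-field model, the numbers $(2n\lambda_k^\circ)^2$ converge jointly to the $\mathsf b_k$. This is the hard edge limit of the Laguerre unitary ensemble [10]. Since $V=n$, part (a) follows. ∎

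### 6.5 Proof of Theorem 2.3(b)

By part (a), $n\lambda_k$ is tight. A unit left singular vector satisfies $n|v_i|^2\le(n\lambda_k)^2M_{ii}$, so the claim follows from Lemma 6.2.

For a unit right singular vector we have $v=Y\hat\Phi v$ and $|\Phi v|=\lambda_k$. Hence
$$\sqrt n\,|v_j|\le n\lambda_k\Big(\frac1n\sum_i|Y_{ji}|^2\Big)^{1/2}+\sum_{i>n}|Y_{ji}|\,\sqrt n\,|\xi_iv|.$$
Each of the $\nu$ additional rows satisfies $\mathbb E\,n|\xi_iv|^2=1$. Lemma 6.2 again gives the claim. The bound on $\|v\|_\infty$ follows by taking $p>1/\varepsilon$. ∎
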